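\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{remark}[thm]{REMARK}
\newenvironment{proof}{\par\smallskip\noindent{\bf Proof.} }
{\hfill$\blacksquare$\par\medskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\Aop}{{\mathbf A}}
\newcommand{\diff}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\centerline{\LARGE Conformal mappings along a line and the}
\smallskip
\centerline{\LARGE sharp exponent in the Hayman--Wu theorem}
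\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\noindent{\bf Integral means of the derivative.}
Write $\calS$ for the univalent functions $\varphi$ in the unit disk $\D$
with $\varphi(0)=0$ and $\varphi'(0)=1$. A basic question about this class is
how often $|\varphi'|$ can be small. On the circles $|z|=r$, the answer is
encoded in the {\sl universal integral means spectrum} ${\mathrm B}(t)$, the
infimum of those $\beta$ for which
$$\int_0^{2\pi}|\varphi'(re^{i\theta})|^t\,\diff\theta
=O\big((1-r)^{-\beta}\big),\qquad r\to1^-,$$
for all $\varphi\in\calS$. Hedenmalm and Shimorin \cite{HS} used area
theorems in weighted Bergman spaces to show that ${\mathrm B}(-2)\le1.218$.
Brennan's conjecture \cite{Br} predicted ${\mathrm B}(-2)=1$, that is,
\begin{equation}
\int_\Omega|g'|^p\,\diff A<+\infty,\qquad \tfrac43<p<4,
\label{brennan}
\end{equation}
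for every conformal map $g$ of a simply connected plane domain $\Omega$ onto
$\D$. The conjecture was proved by OpenAI \cite{OAI} in 2026. Soon afterwards,
Binder, Ivrii, Prause, and Smirnov \cite{BIPS} showed that the spectrum of
bounded maps is at most $t^2/4$ for $|t|\le2$.
\medskip

\noindent{\bf Integrals along a line.}
Brennan's problem has a one-dimensional companion, in which area is replaced
by length on a straight line $L$. The theorem of Hayman and Wu \cite{HW},
with the constant of \O yma \cite{Oy}, says that
\begin{equation}
\int_{L\cap\Omega}|g'|\,\diff s\le4\pi.
\label{HW}
\end{equation}
Fern\'andez, Heinonen, and Martio \cite{FHM} proved that
$g'\in L^p(L\cap\Omega)$ for some absolute $p>1$; see also \cite{AFR,BJ}. The
slit plane suggests that every $p<2$ should be allowed. Baernstein proposed
this as a strong form of Brennan's conjecture, and then disproved it
\cite{Ba}. The critical exponent thus lies strictly between $1$ and $2$. To our
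knowledge, its value has not been found. It cannot be read off from the
spectrum, since ${\mathrm B}(t)>0$ for $t\ne0$.
\medskip

\noindent{\bf The results.} We solve this problem. {\sl The critical exponent
is $\frac32$}, and the analogue of (\ref{brennan}) reads
\begin{equation}
\int_{L\cap\Omega}|g'|^p\,\diff s<+\infty\ \text{ for all $\Omega$ and $L$}
\quad\Longleftrightarrow\quad\tfrac23<p<\tfrac32
\label{range}
\end{equation}
(Theorems \ref{thm-Lp} and \ref{thm-example}). In terms of $\varphi=g^{-1}$,
the integrals of $|\varphi'|^t$ over the level sets $\varphi^{-1}(L)$ are
bounded on $\calS$ precisely when $-\frac12<t<\frac13$. At the critical
exponent, $g'$ always belongs to weak $L^{3/2}$ (Theorem \ref{thm-weak}), but
it need not belong to $L^{3/2}$.

We also find the sharp form of \O ksendal's theorem \cite{Ok} that a null
subset of a line has zero harmonic measure. Let $\omega$ be harmonic measure
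at a point whose distance to $\partial\Omega$ is $1$, and write $|E|$ for
length. Then
\begin{equation}
\sup\big\{\omega(E):\ E\subset L\cap\partial\Omega,\ |E|\le\eps\big\}
\asymp\eps^{1/3},\qquad0<\eps\le1,
\label{third}
\end{equation}
where the supremum also runs over all simply connected $\Omega$ and all lines
$L$ (Theorems \ref{thm-harm} and \ref{thm-order}). For a single interval $E$,
Beurling's estimate gives the exponent $\frac12$. Moreover, the density of
$\omega$ on $L$ always belongs to $L^{3/2}$.
\medskip

\noindent{\bf Underlying ideas.}
It is argued in \cite{HS} that one would like a theorem of Helson--Szeg\H{o}
type, in which a bound on $\log\varphi'$ yields the exact range of integrable
powers. For arc length, the relevant bound is on $\arg\varphi'$, and this
function is in general unbounded. We show that along a line, every conformal
map is dominated by a {\sl non-univalent} one for which it is bounded.

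First we fold the complement of $\Omega$ across $L$. What remains is a
half-plane with pockets attached along intervals. Next we enlarge each pocket
to a whole half-plane, placed on a sheet of its own. The resulting surface is
parametrized by a rational function $f$ with $|\arg f'|<\pi$. Hence
$(f')^{-1/2}$ has positive real part, and this gives the exponent $\frac32$.
Small pockets that are far apart hardly notice whether they may overlap, so
the exponent is sharp for plane domains as well.

The folding is a case of polarization \cite{BT}, and the surface is familiar
from Hermite--Pad\'e approximation of Angelesco systems. The use of
(\ref{HW}) to bound Green potentials is in the spirit of \cite{GGJ,BJ}. Our
examples iterate a local modification, as in \cite{Ba,CM}, but we modify flat
pieces of the boundary instead of tips. We do not use \cite{OAI} or
\cite{BIPS}.
\medskip

\noindent{\bf Notation and classical tools.}
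We take $L=\R$ and write $w=x+iy$. The upper and lower half-planes are $\HH$
and $\HH^-$, the open disk with center $a$ and radius $r$ is $D(a,r)$, and
$D^+(a,r)=D(a,r)\cap\HH$. Unless stated otherwise, $C$ and $c$ are positive
absolute constants.

Throughout, $\Omega\ne\C$ is simply connected and $K=\C\setminus\Omega$, so
that $K\cup\{\infty\}$ is connected. We put
$$w_0=g^{-1}(0),\qquad d(w)=\dist(w,K),\qquad d_0=d(w_0),\qquad y_0=\im w_0.$$
The Green function $G=-\log|g|$ is extended by $0$ to $K\cup\{\infty\}$. It is
continuous away from $w_0$, and $\Delta G=2\pi\omega$ in $\C\setminus\{w_0\}$,
where $\omega$ is harmonic measure at $w_0$. By Koebe's theorem,
\begin{equation}
\varrho(w):=\frac{|g'(w)|}{1-|g(w)|^2}\ge\frac1{4d(w)},\qquad w\in\Omega.
\label{koebe}
\end{equation}

For a compact set $T$, let $u_T$ be the harmonic measure of $T$ in
$\Omega\setminus T$, extended by $1$ to $T$ and by $0$ to $K\setminus T$. It is
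monotone and subadditive in $T$. Beurling's estimate says that
\begin{equation}
u_T(w)\le C\Big(\frac{d(w)}{\dist(w,T)}\Big)^{1/2},\qquad w\notin T.
\label{beurling}
\end{equation}
In particular, $u_T$ is continuous and subharmonic in $\C\setminus T$. See
\cite{GM} for these facts.

\section{Domains that contain a half-plane}

\noindent{\bf A model surface.}
Let $J_1,\ldots,J_n$ be bounded open intervals of $\R$ with disjoint closures,
numbered from left to right. Form a Riemann surface $\calR$ by attaching to
$\HH$ a separate copy of $\HH^-$ along each $J_j$. Let $G_\calR$ be its Green
function with pole $w_0\in\HH$. On the set $F=\R\setminus\bigcup\bar J_j$,
approached from $\HH$, it has a normal derivative $N_\calR=\partial_yG_\calR$.

\begin{lemma}\label{lm-model}
We have
$$\int_FN_\calR^{3/2}\,\diff x\le\frac{2^{3/2}\pi}{\sqrt{y_0}}.$$
\end{lemma}

\begin{proof}
Take copies of the sphere numbered $0,\ldots,n$. For $1\le j\le n$, slit the
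sheets $0$ and $j$ along $\bar J_j$ and join them crosswise. We get a covering
of the sphere of degree $n+1$ with $2n$ simple branch points, so its genus is
$0$. Complex conjugation on each sheet is an anticonformal involution, whose
fixed set separates $\calR$ from its mirror image. We may therefore choose a
global coordinate $\zeta$ in which the involution is $\zeta\mapsto\bar\zeta$
and $\calR=\{\im\zeta>0\}$. We normalize it so that the points $w_0$ and
$\infty$ of sheet $0$ become $i$ and $\infty$.

The covering map $w=f(\zeta)$ is a real rational function. The boundary of
$\calR$ follows $F$ up to the left endpoint of $J_1$. It then runs backwards
along the real axis of sheet $1$, through the point at infinity, to the right
endpoint of $J_1$. There it returns to $F$, and so on. Hence the critical
points $a_j,b_j$ and the finite poles $c_j$ of $f$, which are all simple,
satisfy
$$a_1<c_1<b_1<a_2<\cdots<a_n<c_n<b_n.$$
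Since $f'>0$ on $\zeta(F)$, we have
$$f'(\zeta)=A\prod_{j=1}^n\frac{(\zeta-a_j)(\zeta-b_j)}{(\zeta-c_j)^2},
\qquad A>0.$$
For $\im\zeta>0$, a branch of $\arg f'(\zeta)$ is the total angle subtended at
$\zeta$ by the intervals $(c_j,b_j)$, minus that subtended by the intervals
$(a_j,c_j)$. So $|\arg f'|<\pi$. It follows that $\psi=(f')^{-1/2}$ has
positive real part, and that $\psi>0$ on $\zeta(F)$.

As $G_\calR=\log|(\zeta+i)/(\zeta-i)|$, we have $N_\calR=2\zeta'/(1+\zeta^2)$
on $F$. By the Herglotz representation of $\re\psi$,
$$\int_FN_\calR^{3/2}\,\diff x
=2^{3/2}\int_{\zeta(F)}\frac{\psi(\xi)\,\diff\xi}{(1+\xi^2)^{3/2}}
\le2^{3/2}\int_\R\frac{\re\psi(\xi)}{1+\xi^2}\,\diff\xi
\le2^{3/2}\pi\,|\psi(i)|.$$
Finally, $\zeta$ maps the half-plane $\HH\subset\calR$ into $\HH$. The
Schwarz--Pick lemma gives $|\psi(i)|^2=|\zeta'(w_0)|\le1/y_0$.
\end{proof}

\noindent{\bf Comparison with the model.}
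Suppose now that $w_0\in\HH\subset\Omega$. In $\HH$ we may write
$G=G_\HH+h$, where
\begin{equation}
G_\HH(w)=\frac12\log\Big(1+\frac{4yy_0}{|w-w_0|^2}\Big),\qquad
h(w)=\frac1\pi\int_\R\frac{y\,G(s)}{(x-s)^2+y^2}\,\diff s.
\label{split}
\end{equation}
The quotient $h(x+iy)/y$ increases as $y$ decreases. Hence
\begin{equation}
N(x):=\lim_{y\to0^+}\frac{G(x+iy)}y
=\frac{2y_0}{|x-w_0|^2}+\sup_{y>0}\frac{h(x+iy)}y
\label{defN}
\end{equation}
exists in $(0,+\infty]$ for every real $x$.

\begin{prop}\label{prop-half}
If $w_0\in\HH\subset\Omega$, then
$$\int_{\R\setminus\Omega}N^{3/2}\,\diff x\le\frac{2^{3/2}\pi}{\sqrt{y_0}}.$$
\end{prop}

\begin{proof}
Call the components of $\Omega\cap\R$ {\sl gates}, and those of
$\Omega\cap\HH^-$ {\sl pockets}. Each gate opens into one pocket. Each pocket
has a gate, because $\Omega$ is connected. No pocket has two gates. Otherwise,
we could join a point of one gate to a point of the other by an arc in the
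pocket and by an arc in $\HH$. This Jordan curve in $\Omega$ would surround a
point of $K$ lying between the gates.

Choose finitely many gates, with pockets $U_j$, and in each a relatively
compact open interval $J_j$. The subdomain
$\Omega_J=\HH\cup\bigcup_j(J_j\cup U_j)$ embeds conformally in $\calR$ if we
place $U_j$ on the $j$-th sheet. So its Green function is at most $G_\calR$.
The function $N_J$ that (\ref{defN}) associates with $\Omega_J$ therefore
satisfies $N_J\le N_\calR$ on $\R\setminus\Omega$.

An increasing sequence of such subdomains exhausts $\Omega$, and their Green
functions increase to $G$. Interchanging two suprema in (\ref{defN}), we see
that $N_J$ increases to $N$. The claim follows from Lemma \ref{lm-model} by
monotone convergence.
\end{proof}

\section{Folding the complement}

\noindent{\bf The folded domain.}
We return to a general $\Omega$, with $w_0\in\HH$. Put
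$$K^*=\{x-i|y|:\ x+iy\in K\},$$
and let $\Omega^*$ be the component of $\C\setminus K^*$ that contains $\HH$.
The set $K^*\cup\{\infty\}$ is a continuous image of $K\cup\{\infty\}$, so
$\Omega^*$ is simply connected. Also, $\R\setminus\Omega^*=\R\setminus\Omega$.
Let $G^*$, $h^*$, and $N^*$ be the functions of the previous section for
$\Omega^*$ and the pole $w_0$.

\begin{lemma}\label{lm-fold}
For $w\in\HH$, we have $\max\{G(w),G(\bar w)\}\le G^*(w)$.
\end{lemma}

\begin{proof}
The logarithmic singularities cancel in
$$S(w)=G(w)+G(\bar w)-G^*(w)-G^*(\bar w).$$
Thus $S$ is continuous on the sphere, with $S(\infty)=0$. Let $m\ge0$ be its
maximum. The functions
$$S_1(w)=G(w)-G^*(w),\qquad S_2(w)=G(\bar w)-G^*(w)$$
are subharmonic in $\HH$ and equal $S/2$ on $\R\cup\{\infty\}$. So both are at
most $m/2$ in the closed upper half-plane.

Suppose that $\im w\ge0$ and that $w$ or $\bar w$ lies in $K$. Then
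$G^*(\bar w)=0$, and one of $G(w)$ and $G(\bar w)$ vanishes. Hence $S(w)$
equals $S_1(w)$ or $S_2(w)$, and so $S(\bar w)=S(w)\le m/2$. On the open set
where neither $w$ nor $\bar w$ lies in $K$, the function $S$ is harmonic. The
maximum principle now gives $m\le m/2$. Therefore $m=0$ and $S_1,S_2\le0$.
\end{proof}

\noindent{\bf Harmonic measure of disks.} The function $N^*$ controls
$\omega$ on both sides of the line.

\begin{lemma}\label{lm-disk}
For $x\in\R$ and $0<r\le y_0/4$, we have
$\omega\big(\overline{D(x,r)}\big)\le Cr\,N^*(x)$.
\end{lemma}

\begin{proof}
Take a smooth $\chi\ge0$, supported in $D(x,2r)$, with $\chi=1$ on $D(x,r)$
and $|\Delta\chi|\le Cr^{-2}$. By Lemma \ref{lm-fold},
$$\omega\big(\overline{D(x,r)}\big)\le\frac1{2\pi}\int G\,\Delta\chi\,\diff A
\le\frac C{r^2}\int_{D^+(x,2r)}(G_\HH+h^*)\,\diff A.$$
On this half-disk, $|w-w_0|\ge\frac12|x-w_0|$. So $G_\HH\le8rN^*(x)$ there, by
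(\ref{split}) and (\ref{defN}). For the other term, we use
$$\int_{D^+(x,2r)}\frac{\im w}{|w-s|^2}\,\diff A(w)
\le\frac{Cr^3}{(x-s)^2+r^2},\qquad s\in\R.$$
It shows that the integral of $h^*$ is at most
$Cr^2h^*(x+ir)\le Cr^3N^*(x)$.
\end{proof}

\section{The main inequality}

\noindent{\bf Disks centered on the line.} If we remove from $\Omega$ some
closed disks that meet $K$, the remaining components are still simply
connected. We apply the preceding results to such a component.

\begin{thm}\label{thm-main}
Suppose that $y_0>0$. Let $B_1,\ldots,B_n$ be disjoint closed disks with
centers on $\R$ and radii $r_j\le y_0/8$, each of which meets $K$. Let
$\omega'$ be harmonic measure at $w_0$ in $\Omega\setminus\bigcup B_j$. Then
$$\sum_{j=1}^n\frac{\omega'(B_j)^{3/2}}{r_j^{1/2}}\le\frac C{\sqrt{y_0}}.$$
\end{thm}

\begin{proof}
Let $\Omega'$ be the component of $\Omega\setminus\bigcup B_j$ that contains
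$w_0$, and let $N^*$ refer to the domain obtained by folding $\Omega'$. If
$x\in B_j\cap\R$, then $B_j\subset\overline{D(x,2r_j)}$. So
$N^*(x)\ge c\,\omega'(B_j)/r_j$, by Lemma \ref{lm-disk}. The intervals
$B_j\cap\R$ are disjoint subsets of $\R\setminus\Omega'$, and it remains to
apply Proposition \ref{prop-half}.
\end{proof}

\begin{cor}\label{cor-hit}
Let $T$ be a finite union of closed disks with centers on $\R$, each of which
meets $K$, and let $\rho$ be the sum of their radii. Then
\begin{equation}
u_T(w)\le C\Big(\frac\rho{\dist(w,T)}\Big)^{1/3},\qquad w\notin T.
\label{hit1}
\end{equation}
Moreover, for any position of $w_0$ in $\Omega$,
\begin{equation}
u_T(w_0)\le C(\rho/d_0)^{1/3}.
\label{hit2}
\end{equation}
\end{cor}

\begin{proof}
We first show that $u_T(w)\le C(\rho/|\im w|)^{1/3}$. By symmetry, and since
$u_T\le1$, we may assume that $w\in\Omega$ and $\im w\ge8\rho$. Let $B_j$ be
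the disks whose diameters are the components of $T\cap\R$. They are disjoint,
they cover $T$, each meets $K$, and $\sum r_j\le\rho$. H\"older's inequality
and Theorem \ref{thm-main}, with the pole at $w$, give
$$u_T(w)\le\sum_j\omega'(B_j)
\le\Big(\sum_j\omega'(B_j)^{3/2}r_j^{-1/2}\Big)^{2/3}\rho^{1/3}
\le C\Big(\frac\rho{\im w}\Big)^{1/3}.$$
The mean of $|y|^{-1/3}$ over any disk of radius $R$ is at most $CR^{-1/3}$.
As $u_T$ is subharmonic off $T$, we obtain (\ref{hit1}). If $\rho\le d_0/4$,
then $\dist(w_0,T)\ge d_0/2$, and (\ref{hit2}) follows. Otherwise,
(\ref{hit2}) is trivial.
\end{proof}

\noindent{\bf Harmonic measure on the line.} We can now prove the upper bound
in (\ref{third}).

\begin{thm}\label{thm-harm}
For every Borel set $E\subset L\cap\partial\Omega$, we have
$$\omega(E)\le C\big(|E|/d_0\big)^{1/3}.$$
The density $k$ of $\omega|_L$ satisfies
$\int_Lk^{3/2}\,\diff s\le Cd_0^{-1/2}$.
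\end{thm}

\begin{proof}
We may assume that $E$ is compact. Cover it by finitely many intervals that
meet $E$ and have total length at most $|E|+\eps$. Let $T$ be the union of the
closed disks with these diameters. Then $\omega(E)\le u_T(w_0)$, and
(\ref{hit2}) gives the first claim as $\eps\to0$.

For the second, Harnack's inequality lets us move $w_0$ a distance $d_0/2$
away from $L$. So we may assume that $y_0\ge d_0/2$. By Lemma \ref{lm-disk} and
Lebesgue's differentiation theorem, $k\le CN^*$ almost everywhere. Since $k=0$
on $\R\cap\Omega$, Proposition \ref{prop-half} completes the proof.
\end{proof}

\section{Estimates of the derivative along a line}

\noindent{\bf From harmonic measure to length.} The Hayman--Wu theorem has the
following local form.

\begin{lemma}\label{lm-local}
Let $V\subset\R\cap\Omega$ be compact, and let $T$ be a compact set that
contains $D(x,d(x)/4)$ for all $x\in V$. Then
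$$\int_V|g'|\,\diff x\le C\,u_T(w_0).$$
\end{lemma}

\begin{proof}
Let $g_w$ be a conformal map of $\Omega$ onto $\D$ that vanishes at $w$. Then
$G(w,x)=-\log|g_w(x)|$ is symmetric, and $|g_w'|=(1-|g_w|^2)\varrho$. Put
$$P(w)=\int_V\min\{G(w,x),3\}\,\varrho(x)\,\diff x,\qquad w\in\Omega.$$
Since $\min\{t,3\}\asymp1-e^{-2t}$ for $t>0$, we have
$P(w)\asymp\int_V|g_w'|\,\diff x$. So $P\le C$, by (\ref{HW}).

If $G(w,x)\ge3$, the growth theorem for $g_x^{-1}$ and (\ref{koebe}) give
$$|w-x|\le\frac{4e^{-3}}{(1-e^{-3})^2}\,d(x)<\frac{d(x)}4.$$
Hence $P$ is harmonic in $\Omega\setminus T$. It tends to $0$ at the boundary
of $\Omega$ in the sphere. The maximum principle yields $P\le Cu_T$, and we
take $w=w_0$.
\end{proof}

\noindent{\bf The critical exponent.} Corollary \ref{cor-hit} now gives the
endpoint estimate.

\begin{thm}\label{thm-weak}
For every simply connected domain $\Omega\ne\C$, every line $L$, and every
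$\lambda>0$,
$$\big|\{w\in L\cap\Omega:\ |g'(w)|>\lambda\}\big|
\le\frac C{d_0^{1/2}\lambda^{3/2}}.$$
\end{thm}

\begin{proof}
Let $E$ be a compact subset of the set on the left. By Vitali's lemma, there
are finitely many $x_j\in E$ such that the intervals
$I_j=\R\cap D(x_j,d(x_j)/2)$ are disjoint and
$$|E|\le3\rho,\qquad\rho=\sum_jd(x_j).$$
The distortion theorem in $D(x_j,d(x_j))$ shows that $|g'|\ge c\lambda$ on
$I_j$. Let $V=\bigcup\bar I_j$, and let $T$ be the union of the closed disks
with centers $x_j$ and radii $d(x_j)$. These disks meet $K$. Also,
$d(x)\le\frac32d(x_j)$ on $\bar I_j$, so Lemma \ref{lm-local} applies. Together
with (\ref{hit2}), it gives
$$c\lambda\rho\le\int_V|g'|\,\diff x\le C(\rho/d_0)^{1/3}.$$
Thus $\rho\le Cd_0^{-1/2}\lambda^{-3/2}$.
\end{proof}

\begin{thm}\label{thm-Lp}
For $\frac23<p<\frac32$, there is a constant $C_p$ such that
$$\int_{L\cap\Omega}|g'|^p\,\diff s\le C_p\,d_0^{1-p}$$
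for every simply connected domain $\Omega\ne\C$ and every line $L$.
\end{thm}

\begin{proof}
We scale so that $d_0=1$. For $p\ge1$, we use (\ref{HW}) where $|g'|\le1$ and
Theorem \ref{thm-weak} where $|g'|>1$.

Let $p<1$. If $|x-w_0|\ge R\ge1$, then $d(x)\le2|x-w_0|$, so $D(x,d(x)/4)$ is
disjoint from $D(w_0,R/2)$. By Lemma \ref{lm-local} and (\ref{beurling}), the
integral of $|g'|$ over all such $x\in\R\cap\Omega$ is at most $CR^{-1/2}$. By
H\"older's inequality, the integral of $|g'|^p$ over $R\le|x-w_0|\le2R$ is then
at most $CR^{1-3p/2}$. We sum over $R=1,2,4,\ldots$. The part with
$|x-w_0|\le1$ is bounded by (\ref{HW}) and H\"older's inequality.
\end{proof}

\begin{remark}\rm
For the inverse of the Koebe function, $|g'(x)|\asymp x^{-3/2}$ as
$x\to+\infty$. So the exponents $p\le\frac23$ are excluded in (\ref{range}).
\end{remark}

\section{Sharpness of the estimates}

\noindent{\bf A single gate.} Write $y^+=\max\{y,0\}$. The function
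$$v(w)=\tfrac12\big(y+\re\sqrt{1-w^2}\big)$$
is positive and harmonic off the real rays $|x|\ge1$. The difference $v-y^+$ is
continuous on the sphere, and it vanishes on the rays and at infinity. On the
upper side of the rays, $\partial_yv$ equals
$$\kappa(x)=\frac12\Big(1+\frac{|x|}{\sqrt{x^2-1}}\Big)>1.$$
Put $\Theta(p)=\int_{|x|>1}(\kappa^p-1)\,\diff x$, which is finite and strictly
increasing for $0<p<2$. The substitution $|x|=\frac12(s+s^{-1})$, $0<s<1$,
gives $\kappa=(1-s^2)^{-1}$ and
\begin{equation}
\Theta(\tfrac32)=\int_0^1\frac{(1-s^2)^{-1/2}-1+s^2}{s^2}\,\diff s
=\bigg[\frac{1-\sqrt{1-s^2}}s+s\bigg]_0^1=2.
\label{balance}
\end{equation}
Thus, at $p=\frac32$, the gain outside the gate $(-1,1)$ exactly equals the
length that is lost. More generally, for a continuous nondecreasing function
$\Psi$ on $[0,+\infty)$ with $\Psi(0)=0$, we define the net gain
$$\Aop\Psi(t)=\int_{|x|>1}\big[\Psi(t\kappa(x))-\Psi(t)\big]\,\diff x-2\Psi(t).$$

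We need a bounded version of this configuration. For an integer $R\ge4$, let
$U_R$ be the part of $\HH^-$ inside the circle through $\pm1$ with center
$-iR/4$. Put
$$W_R=D^+(0,R)\cup(-1,1)\cup U_R.$$
This is a Jordan domain in $D(0,R)$, and $\bar U_R\cap\R=[-1,1]$. Let $v_R$ be
harmonic in $W_R$ with boundary values $y^+$. Then $v_R>y^+$ in $W_R$, so
$\partial_yv_R(x)>1$ for $1<|x|<R$, by Hopf's lemma. As $R\to+\infty$, the
function $v-y^+$ tends to $0$ uniformly on $\partial W_R$. Hence
$\sup_{W_R}|v-v_R|\to0$. By reflection, $\partial_yv_R(x)\to\kappa(x)$ for
$|x|>1$.

Choose finitely many disjoint closed intervals in $\{1<|x|<R\}$ that cover this
set up to length $2^{-R}$. If they are short enough, there is a function
$\kappa_R$, constant on each of them, such that
$$\max\{1,\,\partial_yv_R-1/R\}\le\kappa_R<\partial_yv_R$$
there. We set $\kappa_R=0$ elsewhere, and define
$$\Aop_R\Psi(t)=\int_{-R}^R\big[\Psi(t\kappa_R(x))-\Psi(t)\big]\,\diff x.$$
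The integrand is nonnegative except where $\kappa_R=0$, which happens on a set
of length at most $2+2^{-R}$. Also, $\kappa_R\to\kappa$ almost everywhere on
$\{|x|>1\}$. By Fatou's lemma,
\begin{equation}
\liminf\Aop_R\Psi(t_R)\ge\Aop\Psi(t)
\label{fatou}
\end{equation}
along any sequence with $R\to+\infty$ and $t_R\to t>0$.
\medskip

\noindent{\bf Opening many gates.} From now on, $w_0=i$ and
$D^+(0,2)\subset\Omega\subset D(0,2)$. Then $d_0=1$, and $G\le\log3$ on $\R$.
Let $q$ be a function that is a positive constant on each of finitely many
disjoint closed intervals in $[-1,1]$, and is zero elsewhere. We call the pair
$(\Omega,q)$ {\sl admissible} if $\Omega$ coincides with $\HH$ in a
neighborhood of these intervals and $\partial_yG>q$ on them. Our initial pair
is $\Omega=D^+(0,2)$, with $q$ equal to a small constant $c_0$ on $[-1,1]$.

Given an admissible pair and an integer $R\ge4$, select some of the intervals,
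and call their union $X$. Divide them into pieces $[x_0-R\delta,x_0+R\delta]$.
We take the pieces so short that the disks $D(x_0,R\delta)$ are disjoint, have
radius less than $\frac12$, and satisfy the following: on the closure of each,
$\Omega$ coincides with $\HH$ and $G\ge q(x_0)y^+$. For each piece, add
$x_0+\delta W_R$ to $\Omega$, and replace $q$ on the piece by
$q(x_0)\kappa_R((x-x_0)/\delta)$. We call this an {\sl $R$-step on $X$}.

\begin{lemma}\label{lm-step}
An $R$-step produces an admissible pair $(\tilde\Omega,\tilde q)$. Its Green
function satisfies
\begin{equation}
\tilde G(x_0+\delta w)\ge q(x_0)\,\delta\,v_R(w),\qquad w\in W_R,
\label{lower}
\end{equation}
for each piece. For every $\Psi$ as above and every $\lambda>0$,
\begin{equation}
\int_\R\Psi(\tilde q/\lambda)\,\diff x=\int_\R\Psi(q/\lambda)\,\diff x
+\frac1{2R}\int_X\Aop_R\Psi(q/\lambda)\,\diff x.
\label{step}
\end{equation}
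\end{lemma}

\begin{proof}
Each added Jordan domain meets the rest of $\tilde\Omega$ in a half-disk, so
$\tilde\Omega$ is simply connected. On the boundary of $x_0+\delta W_R$ we have
$\tilde G\ge G\ge q(x_0)y^+$. The maximum principle gives (\ref{lower}). Hence
$\partial_y\tilde G>\tilde q$ on the new intervals. On the intervals that were
not selected, this follows from $\tilde G\ge G$. The closure of a new pocket
meets $\R$ only in the closure of its gate, so the pair is admissible. Finally,
(\ref{step}) follows by a change of variables on each piece.
\end{proof}

\noindent{\bf The examples.} The first example completes the proof of
(\ref{range}).

\begin{thm}\label{thm-example}
There is a bounded simply connected domain $\Omega$ such that
$$\int_{\R\cap\Omega}|g'|^p\,\diff x=+\infty\qquad\text{for all }p\ge\tfrac32.$$
\end{thm}

\begin{proof}
It suffices to treat $p=\frac32$. Let $\Psi(t)=t^{3/2}$. By (\ref{balance}) and
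(\ref{fatou}), we can choose integers $R_k$, $k=1,2,\ldots$, such that
$$\Aop_{R_k}\Psi(1)\ge-2^{-k},\qquad
v_{R_k}\ge\tfrac14\ \text{ on }[-\tfrac12,\tfrac12].$$
Start from the initial pair. For $k=1,2,\ldots$ in turn, perform the $R_k$-step
$R_k$ times, always on all the intervals. By (\ref{step}) and homogeneity, the
$k$-th block of steps multiplies $\int q^{3/2}\diff x$ by at least
$$\big(1-2^{-k}/(2R_k)\big)^{R_k}\ge1-2^{-k-1}.$$
So this integral never falls below half its initial value.

Let $\Omega$ be the union of this increasing sequence of domains. It is simply
connected, and the endpoints of every gate lie outside it. On the middle half
of a gate $(x_0-\delta,x_0+\delta)$, we therefore have $d\le\delta$. By
(\ref{lower}), we also have $G\ge q(x_0)\delta/4$ there, where $q$ is the
function before the step that opened the gate. Since $G\le\log3$ on $\R$, it
follows from (\ref{koebe}) that
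$$|g'|\ge\frac{1-e^{-2G}}{4d}\ge c\,q(x_0).$$
The middle half of the gate is the fraction $1/(2R_k)$ of its piece. So the
gates opened in one step of the $k$-th block contribute at least $c/R_k$ to
$\int|g'|^{3/2}\diff x$. All the gates are disjoint, and every block
contributes at least $c$. Hence the integral diverges.
\end{proof}

The second example gives the lower bound in (\ref{third}).

\begin{thm}\label{thm-order}
For every sufficiently small $\eps>0$, there are a simply connected domain
$\Omega$ with $d_0=1$ and a set $E\subset\R\cap\partial\Omega$ such that
$|E|=\eps$ and $\omega(E)\ge c\,\eps^{1/3}$.
\end{thm}

\begin{proof}
For $M\ge2$, let $\Psi(t)=\min\{t,M\}^{3/2}+\min\{t,M\}^{7/4}$. If $0<t\le1$,
then (\ref{balance}) gives
$$\Aop\Psi(t)\ge t^{7/4}\Big(\Theta(\tfrac74)-2
-2\int_{\{\kappa>M\}}\kappa^{7/4}\,\diff x\Big).$$
As $2<\Theta(\frac74)<+\infty$, we can fix an absolute $M$ for which the right
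side is positive.

Let $\lambda>c_0$. By (\ref{fatou}) and compactness, there are $R$ and $\eta>0$
such that $\Aop_R\Psi\ge\eta$ on $[c_0/\lambda,1]$. Starting from the initial
pair, perform $R$-steps repeatedly, each time on $X_n=\{0<q_n<\lambda\}$, where
$q_n$ is the current function. The nonzero values of $q_n$ are at least $c_0$.
By (\ref{step}), the integrals $I_n=\int\Psi(q_n/\lambda)\,\diff x$ satisfy
$$I_{n+1}\ge I_n+\frac\eta{2R}\,|X_n|,\qquad
2(c_0/\lambda)^{3/2}\le I_n\le2\Psi(M).$$
Hence $|X_n|\to0$. For large $n$, we thus have
$$\big|\{q_n\ge\lambda\}\big|\ge\frac{(c_0/\lambda)^{3/2}}{\Psi(M)}.$$
Choose $\lambda$ so that the right side equals $\eps$, and let $E$ be a subset
of $\{q_n\ge\lambda\}$ of length $\eps$. In the $n$-th domain, harmonic measure
has density $\partial_yG/(2\pi)\ge\lambda/(2\pi)$ on $E$. So
$\omega(E)\ge\lambda\eps/(2\pi)=c\,\eps^{1/3}$.
\end{proof}

\section{Extensions of the method}

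\noindent{\bf Circles and analytic curves.} Although the folding is a global
operation, the resulting estimate can be localized.

\begin{thm}
Let $\Gamma$ be a compact regular real-analytic Jordan arc or Jordan curve.
Then $g'$ belongs to weak $L^{3/2}$ on $\Gamma\cap\Omega$.
\end{thm}

\begin{proof}
Here the constants may depend on $\Gamma$, $\Omega$, and $w_0$. Bishop and
Jones \cite{BJ} proved that (\ref{HW}) holds for every Ahlfors regular curve,
with a bound that depends only on the curve. So the proofs of Lemma
\ref{lm-local} and Theorem \ref{thm-weak} apply to $\Gamma$, once we know that
$u_T(w_0)\le C\rho^{1/3}$ for disks that are centered on $\Gamma$ and meet $K$.

We may assume that $\rho$ is small. By subadditivity, we may also assume that
the centers lie on $\Phi([-1,1])$, where $\Phi$ is one of finitely many
univalent maps of $D(0,5)$ whose images have diameter less than $d_0$. Then
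$w_0$ lies outside the image of $\Phi$. The set $\Phi^{-1}(T)$ is covered by
disks in $D(0,\frac32)$ that are centered on $\R$, meet $\Phi^{-1}(K)$, and
have radii with sum at most $C\rho$.

Let $m_r$ be the maximum of $u_T\circ\Phi$ on $|w|=r$. The components of
$D(0,4)\setminus\Phi^{-1}(K)$ are simply connected. We apply (\ref{hit1}) to
each of them, and the maximum principle gives $m_2\le m_4+C\rho^{1/3}$.

Let $Q$ be the closure of $\Phi(D(0,2))$. Outside $Q$, we have
$u_T\le m_2u_Q$. The function $u_Q$ is subharmonic off $Q$ and vanishes on
$K\setminus Q$. So its maximum $\theta$ on $\Phi(\{|w|=4\})$ is less than $1$.
Thus $m_4\le\theta m_2$, and $u_T(w_0)\le m_2\le C\rho^{1/3}/(1-\theta)$.
\end{proof}

\noindent{\bf An inequality with the best constant.} For a circle centered at
the pole, Proposition \ref{prop-half} has an exact counterpart.

\begin{prop}
Suppose that $\D\subset\Omega$ and $w_0=0$. On the unit circle $\T$, put
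$N(w)=\lim_{r\to1^-}G(rw)/(1-r)$. Then
$$\int_{\T\setminus\Omega}N^{3/2}\,\diff s\le2\pi,$$
with equality for $\Omega=\D$.
\end{prop}

\begin{proof}
We may assume that $\T\not\subset\Omega$. Then each component of
$\Omega\setminus\bar\D$ is simply connected and has exactly one gate on $\T$.
A branch of $\sigma=\log w$ embeds it in the right half-plane. For a
nonnegative harmonic function $h$ in $\D$, the product $h(rw)(1+r)/(1-r)$
increases with $r$. So the exhaustion in Proposition \ref{prop-half} applies.
It reduces the claim to the surface $\calR$ obtained by attaching right
half-planes to $\D$, through $w=e^\sigma$, along finitely many arcs with
disjoint closures.

As in Lemma \ref{lm-model}, the double of $\calR$ is a sphere. Choose a
coordinate in which $\calR=\{|\zeta|<1\}$ and $\zeta(0)=0$. The differential
$\diff w/w=\diff\sigma$ takes the form $H(\zeta)\,\diff\zeta/\zeta$, where $H$
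is rational, has no zeros or poles in $\D$, and satisfies $H(0)=1$. On the
boundary arcs that come from $\T$, we have $H=1/N_\calR>0$. Between two
consecutive such arcs, $H$ has a simple zero, a double pole, and a simple zero,
in this order.

So $\arg H$ takes a single value $2\pi m$ on all these arcs, and the values
$2\pi m\pm\pi$ on the rest of the circle. For the branch with $\arg H(0)=0$,
this forces $m=0$. Hence $H^{-1/2}$ has positive real part, and
$$\int N_\calR^{3/2}\,|\diff w|
\le\int_{|\zeta|=1}\re H^{-1/2}\,|\diff\zeta|\le2\pi.$$
\end{proof}

\noindent{\bf Remaining questions.} We do not know whether the critical
exponent is $\frac32$ for every $C^1$ curve, since Lemma \ref{lm-fold} requires
an exact reflection. The method also leaves open the value of the universal
spectrum of bounded maps for $0<|t|<2$.

\end{document}
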